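\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thmn0}{Theorem}

\newcommand{\p}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Hermitian bundles and stably rational cubic fourfolds]{Hermitian bundles on double planes and the stable rationality of some cubic fourfolds of discriminant 32}
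\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Russo and Staglian\`o proved that the cubic fourfolds of discriminant $26$ and $38$ are rational. We consider the Hassett divisor $\cC_{32}$ and show that $X\times\p^1$ is rational for every $[X]\in\cC_{32}$ carrying an algebraic class of odd intersection with the labelling class. These cubics form infinitely many $18$-dimensional families, whose union is dense in $\cC_{32}$.
\end{abstract}

\maketitle

\section*{Introduction}
It is not known which smooth complex cubic fourfolds are rational, or stably rational. Let $\cC$ be their moduli space, let $h$ be the hyperplane class of $X\subset\p^5$ and put $A(X)=H^4(X,\Z)\cap H^{2,2}(X)$. The Hassett divisor $\cC_d\subset\cC$ consists of the cubics with a \emph{labelling} of discriminant $d$, that is, a primitive rank two sublattice of $A(X)$ of discriminant $d$ containing $h^2$, see \cite{Has00}. Russo and Staglian\`o proved that every cubic in $\cC_{26}$ and $\cC_{38}$ is rational \cite{RS1}, as was known for $\cC_{14}$, and later they added $\cC_{42}$ \cite{RS2}. This list cannot continue indefinitely. The very general cubic is irrational \cite{KKPY}, and according to the recent preprint \cite{OAI} so is the very general member of $\cC_d$ for all large admissible $d$.

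The other known rational cubics occur in codimension at least two. Three further divisors are known to contain a dense set of rational members: $\cC_8$ \cite{Has99,Singh}, $\cC_{18}$ \cite{AHTV} and $\cC_{24}$ \cite{Has24}. In each case the cubic has a twisted K3 surface $(S,\alpha)$, with $\alpha$ killed by $2$ or by $3$, and rational cubics appear where $\alpha$ vanishes. A few more families are found in \cite{FL,YY}, and explicit stably rational cubics are constructed in \cite{TZ}. Among the discriminants $d\le 42$ with a twisted K3 surface in the sense of \cite{Huy}, only $d=32$ is left, and there $\alpha$ has order four.

A labelling of discriminant $32$ has a basis $h^2,\Sigma$ with $h^2\cdot\Sigma=10$ and $\Sigma^2=44$. We prove the following.

\begin{thmn0}
Let $[X]\in\cC_{32}$, with labelling $\langle h^2,\Sigma\rangle$. If $T\cdot\Sigma$ is odd for some $T\in A(X)$, then $X\times\p^1$ is rational.

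These cubics form infinitely many divisors in $\cC_{32}$, whose union is dense in the Euclidean topology. Each $\cC_d$ with $d\ne32$ contains only finitely many of these divisors.
\end{thmn0}

By the last assertion, all but finitely many of these families lie outside $\cC_{14}\cup\cC_{26}\cup\cC_{38}\cup\cC_{42}$ and outside the codimension two loci recalled above. The Theorem falls short of the result of \cite{RS1} in two respects: it does not cover a whole Hassett divisor, and our proof does not remove the factor $\p^1$.

The proof starts from the embedding of $X$ in the symplectic eightfold of Lehn, Lehn, Sorger and van Straten \cite{LLSvS}. For very general $[X]\in\cC_{32}$ we use it to realize $X$ as a family of twisted Hermitian bundles $P$ of rank eight on a double plane. A rigid bundle $A$ admits a pencil of maps to a general $P$, and their cokernels turn out to be rank two bundles on curves of genus two. Hence $X\times\p^1$ is birational to a fibration in intersections of two quadrics in $\p^5$ over a rational surface (Theorem \ref{fibration}). To reach the cubics with $\alpha=0$ we do not follow the degeneration of this fibration. We apply a specialization criterion which only asks that the fibres be rational over henselian fields (Theorem \ref{criterion}).

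Several of these ideas come from earlier work. The parity condition is modelled on \cite{Has99}. Cubics containing a plane were embedded in moduli spaces of twisted objects by Ouchi \cite{Ouchi}, and the description of $X$ as a fixed component of an involution is the starting point of \cite{FMOS}. Modifying sheaves by a rigid bundle is a technique of Mukai, Markman and Yoshioka. Theorem \ref{criterion} is a variant of the specialization theorems of \cite{NS,KT}, which we deduce from the work of Hrushovski and Kazhdan \cite{HK}. No computer calculation is used.

\section{Rationality via fibrations over valued fields}

Let $\K=\bigcup_{n}\C(\!(t^{1/n})\!)$ and let $R\subset\K$ be its valuation ring.

\begin{thm}\label{criterion}
Let $\mathcal V$ be a smooth projective $R$-scheme with connected fibres. Suppose that $\mathcal V_\K$ is birational to a variety $Y$ with a smooth projective morphism $Y\to U$ onto a rational $\K$-variety. Suppose also that $Y_y$ is $\LL$-rational for every henselian valued extension $\LL/\K$ and every $y\in U(\LL)$. Then the special fibre $\mathcal V_0$ is rational.
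\end{thm}

\begin{proof}
We work in a sufficiently saturated algebraically closed valued field $\Omega\supset\K$, with sets definable over $\K$, that is, with semialgebraic sets. Hrushovski and Kazhdan attach to every definable set of dimension at most $n$ a class in the Grothendieck group of complex varieties of dimension at most $n$; see \cite[Theorems 8.8 and 10.5]{HK}, where the relevant map is $\mathcal E'_n$. Keeping only the birational types of the $n$-dimensional components, as in \cite[Proposition 2.3.1]{NO}, we get an invariant $\vol_n$ with values in the free abelian group on the birational types of complex $n$-folds. It has the following properties.
\begin{itemize}
\item It is additive and invariant under definable bijections.
\item It vanishes on sets of dimension less than $n$.
\item It sends the generic fibre of a smooth proper $R$-scheme of relative dimension $n$ to the birational type of the special fibre.
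\end{itemize}

Let $n=\dim Y$ and let $r=n-\dim U$. For $y\in U(\Omega)$, let $\LL\subset\Omega$ be the henselization of $\K(y)$. Every element of $\LL$ is definable over $\K(y)$. By hypothesis there is therefore a formula, with parameter $y$, defining a bijection between subsets of $Y_y$ and of $\p^r$ whose complements have dimension less than $r$. For a fixed formula this is a definable condition on $y$. By compactness, finitely many formulas suffice for all $y$. Patching them, we obtain a definable bijection between subsets of $Y$ and of $U\times\p^r$ whose complements have dimension less than $n$. Thus
$$[\mathcal V_0]=\vol_n(\mathcal V_\K)=\vol_n(Y)=\vol_n(U\times\p^r)=\vol_n(\p^n_\K)=[\p^n_\C].\qedhere$$
\end{proof}

In our application the fibres are moduli spaces $\SU_C(2,\xi)$ of stable rank two bundles, with determinant $\xi$ of odd degree $d$, on a smooth curve $C$ of genus two. Over an algebraically closed field of characteristic zero, $\SU_C(2,\xi)$ is a smooth intersection of two quadrics in $\p^5$. For $N\in\Pic^{(d-1)/2}(C)$ the nonsplit extensions of $\xi\otimes N^{-1}$ by $N$ form a line on it, and distinct $N$ give distinct lines, see \cite{New,NR}. We record two classical consequences.

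\begin{lem}\label{genus2}
Let $C$ and the line bundle $\xi$ be defined over a field $k$ of characteristic zero.
\begin{enumerate}
\item[(a)] $\SU_C(2,\xi)$ is $k$-rational.
\item[(b)] Over $\bar k$, each $F\in\SU_C(2,\xi)$ has only finitely many line subbundles of degree $(d-1)/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Products of powers of $\xi$ and $\omega_C$ have all degrees, so we may assume $d=3$. Then every $F$ has a nonzero section. The bundles with a section vanishing at some point form a one-parameter family of lines, so a general $F$ is an extension of $\xi$ by $\cO_C$. Hence the $k$-rational map $\p(H^1(\xi^{-1}))=\p^3\dashrightarrow\SU_C(2,\xi)$ is dominant. Its fibres are images of open subsets of $\p(H^0(F))$, so it is birational.

(b) For $N$ of degree $(d-1)/2$ we have $\dim\Hom(N,F)\le1$. Otherwise some nonzero map would vanish at a point, against stability. The lines through $[F]$ lie in the tangent $\p^3$. They cannot fill a surface, since it would have degree at most two, while the Picard group of the threefold is generated by the hyperplane class.
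\end{proof}

\section{Cubics in \texorpdfstring{$\cC_{32}$}{C32} via Hermitian bundles on a double plane}\label{herm}

We first describe the twisted K3 surface of a labelled cubic $[X]\in\cC_{32}$, following \cite{AT,Huy}. Let $L$ be $H^4(X,\Z)_{\rm prim}$ with the opposite of the intersection form, viewed as a Hodge structure of weight two. The class $\kappa=3\Sigma-10h^2\in L$ has square $-96$, and $\kappa/3$ generates $L^\vee/L\cong\Z/3$. Let $A_2=\Z\lambda+\Z\mu$, with $\lambda^2=\mu^2=2$ and $\langle\lambda,\mu\rangle=1$, be of type $(1,1)$. Put
$$v=2\mu-\lambda,\qquad u=-\tfrac13(4v+\kappa),\qquad \widetilde H=(A_2\oplus L)+\Z u.$$
Then $\widetilde H$ is even unimodular of signature $(4,20)$, and
$$v^2=6,\quad u^2=\langle u,\lambda\rangle=\langle v,\lambda\rangle=0,\quad \langle v,\mu\rangle=3,\quad\langle u,\mu\rangle=-4 .$$
The orthogonal projections give isomorphisms
\begin{equation}\label{proj}
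\widetilde H/A_2\cong L^\vee\cong H^4(X,\Z)/\Z h^2,
\end{equation}
which respect Hodge classes. In particular $\lambda,\mu,u$ span a primitive sublattice.

We can thus write $\widetilde H=\Z\oplus\Lambda\oplus\Z$, where $\Lambda$ is the K3 lattice and $\langle(r,x,s),(r',x',s')\rangle=xx'-rs'-r's$, in such a way that
$$u=(0,0,1),\qquad\lambda=(0,H,0),\qquad\mu=(4,b,*).$$
Put $B=b/4-H/8$, so that $B\cdot H=0$. The period of $X$ is orthogonal to $u,\lambda,\mu$, hence of the form $(0,\sigma,B\cdot\sigma)$ with $\sigma\cdot H=0$. Let $S$ be the K3 surface with period $\sigma$, marked so that $H$ is nef. Let $\alpha\in\Br(S)$ be the class defined by $B$; it is also the image of $b \bmod 4\in H^2(S,\mu_4)$. Then $\widetilde H$ is the twisted Mukai lattice of $(S,B)$, see \cite{HS}.

\medskip
\emph{In the rest of this section and in Section \ref{quadrics} we assume $A(X)=\langle h^2,\Sigma\rangle$.} Then $\Pic(S)=\Z H$, so $S$ is a double plane and all curves in $|H|$ are integral. We denote by $\iota$ the covering involution and by $\Gamma\in|3H|$ its fixed curve, a smooth plane sextic. Sheaves on $S$ are $\alpha$-twisted unless otherwise stated.

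We write $[r,c,s]$ for the twisted Mukai vector $e^B(r,cH,s)$, whose square is $2c^2-2rs$. Thus
$$\lambda=[0,1,0],\quad u=[0,0,1],\quad \mu=[4,\tfrac12,-\tfrac3{16}],\quad v=[8,0,-\tfrac38].$$
The class of a sheaf is an integral combination of $\lambda,\mu,u$. So its rank is $r=4n$, and $c\in\frac n2+\Z$, $s\in-\frac{3n}{16}+\Z$. Its slope is $c/r$. A slope stable sheaf is simple, hence its class has square at least $-2$:
\begin{equation}\label{mukai}
s\le (c^2+1)/r .
\end{equation}
Every torsion free sheaf of rank four is slope stable, and for it we get
\begin{equation}\label{rank4}
s\le-\tfrac3{16}\ \text{ if } c=\pm\tfrac12,\qquad s\le\tfrac{13}{16}\ \text{ if } c=\pm\tfrac32 .
\end{equation}

We use the following results of Yoshioka \cite{Yos}. Moduli spaces of semistable twisted sheaves are projective, and their stable loci are smooth and symplectic. For a primitive class $w$ of positive rank with $w^2\ge-2$, the moduli space $M(w)$ is nonempty. If $w^2\ge2$, it is of $K3^{[w^2/2+1]}$-type and the Mukai map $w^\perp\to H^2(M(w),\Z)$ is a Hodge isometry.

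Since $\iota^*B=-B$, the formula $DE=\iota^*E^\vee$ defines a duality on $\alpha$-twisted bundles. It acts on $\widetilde H$ as the reflection in $\lambda$, so it sends $[r,c,s]$ to $[r,-c,s]$. The functor $D^2$ is the tensor product with a line bundle of trivial Chern class, so there is an isomorphism $\eta:\mathrm{id}\to D^2$. After rescaling $\eta$, the rule $\varphi\mapsto\varphi^*=D\varphi\circ\eta$ is an involution, which lifts $\iota$ to the untwisted bundle $\mathcal Hom(E,DE)$. At the points of $\Gamma$ it is the transposition of bilinear forms, up to a sign independent of $E$. Replacing $\eta$ by $-\eta$ if necessary, we make this sign $-1$. We call $\varphi:E\to DE$ \emph{Hermitian} if $\varphi^*=\varphi$. Thus \emph{Hermitian forms are alternating along $\Gamma$}.

Let $Q$ be a point or $\p^1$ and let $\cE$ be an untwisted $\iota$-equivariant bundle on $Q\times S$. Denote by $\chi^\pm$ the Euler characteristics of the two eigenspaces of its cohomology, and by $\cE^\pm$ the two eigenbundles on $Q\times\Gamma$. The normal bundle of $\Gamma$ is $\omega_\Gamma$, so the holomorphic Lefschetz formula reads
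\begin{equation}\label{lef}
\chi^+-\chi^-=\frac12\int_{Q\times\Gamma}(\ch\cE^+-\ch\cE^-)\operatorname{td}(Q).
\end{equation}

\begin{thm}\label{embedding}
The moduli space $M=M(v)$ is fine and parametrizes slope stable bundles. There is an embedding $X\subset M$ such that each bundle $P_x$, $x\in X$, has a nondegenerate Hermitian form.
\end{thm}

\begin{proof}
The space $M$ is fine because $\langle v,\mu\rangle=3$ and $\langle v,u\rangle=-8$. Its members are slope stable, since no sheaf of rank four has $c=0$. They are locally free by \eqref{mukai} applied to their double duals. Hence $D$ defines an involution $j$ of $M$.

We have $H^2(M,\Z)=v^\perp=\Z\lambda\oplus L$, as both lattices have discriminant $\pm6$. By the definition of the Mukai map, $j^*$ is the reflection in $\lambda$ up to sign. It fixes an ample class, whereas the Hodge classes in $L$ have negative square. So $j^*$ is $1$ on $\lambda$ and $-1$ on $L$, and one of $\pm\lambda$ is ample.

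The cubic $X$ contains no plane, so it lies in the eightfold $Z$ of \cite{LLSvS}. This is a manifold of $K3^{[4]}$-type with a polarization of square $2$ and divisibility $2$. It has an involution whose invariant lattice is spanned by the polarization, and $X$ is a component of the fixed locus; see \cite[Section 1.1]{FMOS} and the references there. The primitive part of $H^2(Z,\Z)$ is Hodge isometric to $L$ \cite[Theorem 1]{AG}. We obtain a Hodge isometry $H^2(Z,\Z)\cong H^2(M,\Z)$ which matches the two polarizations. For type $K3^{[4]}$ every orientation preserving isometry is a parallel transport, so the Torelli theorem gives $Z\cong M$ \cite[Theorem 1.3 and Lemma 9.2]{Mar}. An automorphism of $M$ is determined by its action on $H^2$. Therefore $X$ is a component of the fixed locus of $j$.

Each $P_x$ now has an isomorphism $\varphi_x:P_x\to DP_x$, unique up to a scalar. We have $\varphi_x^*=\varepsilon\varphi_x$ for a sign $\varepsilon$ independent of $x$, and it remains to show $\varepsilon=1$.

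Let $\ell\subset X$ be a line, let $\cP$ be the universal bundle on $\ell\times S$ and put $\cE=\mathcal End(\cP)$. Taking adjoints with respect to $\varphi_x$ makes $\cE$ equivariant. Its direct images on $\ell$ are $R^0=\cO_\ell$, which is invariant, $R^2=\cO_\ell$, which is anti-invariant, and $R^1=T_M|_\ell$. The differential of $j$ is the opposite of the adjoint. So the anti-invariant part of $R^1$ is $T_X|_\ell$, of rank $4$ and degree $3$, and the invariant part has rank $4$ and degree $-3$. This gives
$$\chi^+-\chi^-=(1-1)-(1-7)=6 .$$
Let $\pm x_1,\dots,\pm x_4$ be the Chern roots of $\cP$ on $\ell\times\Gamma$, normalized to have sum zero. Then $c_2(\cE|_{\ell\times\Gamma})=-16\sum x_i^2$. If $\varepsilon=1$, the bundles $\cE^+$ and $\cE^-$ are the normalized exterior and symmetric squares of $\cP$. If $\varepsilon=-1$, they are interchanged. Thus $\ch\cE^+-\ch\cE^-=-\varepsilon(8+4\sum x_i^2)$, and \eqref{lef} becomes
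$$\varepsilon\, c_2(\cE)\cdot[\ell\times\Gamma]=48 .$$
But $c_1(\cE)=0$ and $\cE$ is slope semistable on each $\{x\}\times S$. Bogomolov's inequality for the nef classes $\{x\}\times S$ and $H$ \cite[Theorem 3.2]{Lan} gives $c_2(\cE)\cdot H\ge0$. Hence $\varepsilon=1$.
\end{proof}

\section{Cubics in \texorpdfstring{$\cC_{32}$}{C32} and intersections of two quadrics}\label{quadrics}

A complex curve has trivial Brauer group, so twisted sheaves on it may be treated as ordinary ones. We call a $2\alpha$-twisted line bundle $\xi$ on a smooth curve in $S$ \emph{odd} if $\xi\otimes N^{-2}$ has odd degree for one, hence every, $\alpha$-twisted line bundle $N$.

\begin{thm}\label{fibration}
Assume $A(X)=\langle h^2,\Sigma\rangle$. There are a rational surface $U$, a family of smooth curves $C_y\in|H|$, $y\in U$, and a fibrewise odd $2\alpha$-twisted line bundle $\xi$ on the total space of this family, with the following property. The fivefold $X\times\p^1$ is birational to the relative moduli space $Y\to U$ of stable $\alpha$-twisted bundles of rank two on $C_y$ with determinant $\xi_y$.
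\end{thm}

The proof needs three lemmas. Let $A$ be the stable sheaf of class
$$v-2\lambda+u=[8,-2,\tfrac58],$$
which has square $-2$. As for $M$, it is slope stable and locally free. Recall that a stable sheaf whose class has square $-2$ is determined by its class.

\begin{lem}\label{rigid}
\begin{enumerate}
\item[(a)] A torsion free sheaf of class $[r,c,s]$ whose Harder--Narasimhan slopes lie in $[-\frac14,\frac14]$ satisfies $s\le 5r/64$.
\item[(b)] The space $V$ of Hermitian forms on $A$ has dimension three.
\item[(c)] Every nonzero $\varphi\in V$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(a) It suffices to treat the slope stable factors. Those of rank four satisfy the strict inequality by \eqref{rank4}. For $r\ge8$, \eqref{mukai} gives $s\le r/16+r/64$. Note that equality holds only if every factor is $A$ or $DA$.

(b) An extension $0\to A\to G\to DA\to0$ has class $[16,0,\frac54]$, which gives equality in (a). So $G$ contains $DA$ as its factor of maximal slope. Since $\Hom(DA,A)=0$, the extension splits. By Serre duality $\mathcal Hom(A,DA)$ has no higher cohomology, and its Euler characteristic is $18$. Its eigenbundles on $\Gamma$ consist of the alternating and of the symmetric forms, and they have first Chern classes $14H$ and $18H$. As $H\cdot\Gamma=6$, formula \eqref{lef} gives $\chi^+-\chi^-=-12$. Hence $\dim V=3$.

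(c) Otherwise $\varphi$ induces a generically nondegenerate Hermitian form on the rank four bundle $I=(A/\ker\varphi)^{\vee\vee}$. Its determinant is a nonzero section of $\cO_S(-2c(I)H)$. Since $c(I)>-1$ by stability, we get $c(I)=-\frac12$, so the determinant is a linear form on $\p^2$. Along $\Gamma$ it is locally the square of a Pfaffian. The corresponding line is then tritangent to $\Gamma$ and its preimage in $S$ is reducible, against $\Pic(S)=\Z H$.
\end{proof}

For $g:A\to P_x$ we write $g^*=Dg\circ\varphi_x:P_x\to DA$, so that $g^*g\in V$.

\begin{lem}\label{inj}
For every $x\in X$ the space $\Hom(A,P_x)$ has dimension at least two and its general element is injective. The cokernel $F$ of an injective element is a stable sheaf of class $[0,2,-1]$.
\end{lem}

\begin{proof}
Put $P=P_x$. We have $\chi(A,P)=2$ and $\Hom(P,A)=0$, which gives the bound on the dimension.

Suppose that no element is injective. For $g\neq0$ the image $I_g$ and the kernel $A_g$ have rank four. By stability $c(I_g)=-\frac12$ and $c(A_g)=-\frac32$. Since $-\frac3{16}+\frac{13}{16}=\frac58$, both sheaves attain the bounds \eqref{rank4}. It follows that $I_g$ is saturated in $P$, hence locally free, and that the class of $A_g$ has square $-2$. So $A_g$ is isomorphic to a bundle $A'$ independent of $g$. Moreover $g^*g=0$ by Lemma \ref{rigid}(c). Thus $P/I_g$ embeds in $DI_g$, and they are equal because they have the same class.

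Take independent elements $g_1,g_2$. If both their images and their kernels were different, then $I_{g_1}\cap I_{g_2}=0$ and $A_{g_1}\cap A_{g_2}=0$, since ranks are multiples of four. Then $g_1+g_2$ would be injective. So the members of the pencil have a common image or a common kernel. In both cases their images are isomorphic to a fixed bundle $I$, and on $S\times\p^1$ we get, respectively,
\begin{gather*}
0\to A'\boxtimes\cO(-1)\to A\boxtimes\cO\to I\boxtimes\cO(1)\to0,\\
0\to I\boxtimes\cO(-1)\to P\boxtimes\cO\to DI\boxtimes\cO(1)\to0 .
\end{gather*}
Here we used that a family of isomorphic simple bundles is constant up to a line bundle on $\p^1$, whose degree can be read on $\{p\}\times\p^1$. Pushing forward to $S$ gives $A\cong I^{\oplus2}$ or $P\cong DI^{\oplus2}$, against stability.

Finally let $g$ be injective. Its cokernel $F$ is pure of class $[0,2,-1]$. If $F$ were not stable, it would have a subsheaf of class $[0,1,n]$ with $n\ge0$. The preimage of this subsheaf lies between $A$ and $P$, so its Harder--Narasimhan slopes are in $[-\frac14,0]$. Its class is $[8,-1,\frac58+n]$.
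If $n>0$, this contradicts Lemma \ref{rigid}(a). If $n=0$, equality holds there, which is possible in rank eight only for $c=\pm2$.
\end{proof}

For a pure one-dimensional sheaf $F$ put $F'=\iota^*\mathcal Ext^1(F,\cO_S)$. This duality sends $[0,c,s]$ to $[0,c,-s]$ and preserves stability. It also preserves supports in $|H|$ and $|2H|$, since these curves are $\iota$-invariant.

\begin{lem}\label{hom}
Let $F$ be stable of class $[0,2,-1]$ and suppose that $F$ is not an $\cO_C$-module for any $C\in|H|$. Then $\dim\Hom(F,F')\le3$. If equality holds, all components of the support of $F$ are rational.
\end{lem}

\begin{proof}
Let $G_1,G_2$ be torsion free sheaves of rank one on an integral curve and let $n=s(G_2)-s(G_1)$. A nonzero map $G_1\to G_2$ has a cokernel of length $n$. Imposing zeros at smooth points, we get $\dim\Hom(G_1,G_2)\le\max(n+1,0)$. If equality holds and $n\ge1$, then $G_2\cong G_1(p_1+\dots+p_n)$ for any distinct smooth points $p_i$. In that case two general points of the normalization are linearly equivalent, so the curve is rational. This proves the lemma when the support of $F$ is integral.

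Otherwise the support is $C_1+C_2$, with $C_i\in|H|$ possibly equal. Let $F_i$ and $G_i$ be the restrictions of $F$ and $F'$ to $C_i$, modulo torsion. By hypothesis they have rank one. The kernel $N_i$ of $F'\to G_i$ is torsion free of rank one on $C_{3-i}$. Stability gives
$$s(F_i)\ge0,\qquad s(G_i)\ge1,\qquad s(N_i)=1-s(G_i)\le 0 .$$
Multiplication by the equation of $C_1$ embeds $G_2(-H)$ in $N_1$, so $s(G_1)+s(G_2)\le3$. We may thus assume $s(G_1)=1$. In the exact sequence
$$0\to\Hom(F_2,N_1)\to\Hom(F,F')\to\Hom(F_1,G_1)$$
the outer terms have dimension at most $1$ and at most $2$. If the middle term has dimension $3$, then $C_1$ is rational and $s(F_1)=0$. If moreover $C_2\ne C_1$, the dual of $F_1$ is a subsheaf of $N_2$ with $s=0$. Hence $s(G_2)=1$, and by symmetry $C_2$ is rational too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibration}]
Let $m\ge2$ be the minimum of $\dim\Hom(A,P_x)$ on $X$. Let $W$ be the variety of pairs $(x,[g])$ such that $x$ attains this minimum and $g:A\to P_x$ is injective. Since $M$ is fine, $W$ is birational to $X\times\p^{m-1}$. Consider the morphisms
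\begin{align*}
q&:W\to\p(V)=\p^2,&(x,[g])&\mapsto[g^*g],\\
\gamma&:W\to M([0,2,-1]),&(x,[g])&\mapsto F=\operatorname{coker}g .
\end{align*}

From $\Ext^1(A,A)=0$ we get $\dim\Hom(A,F)=m-1$. As $\chi(A,F)=0$ and $\Hom(F,A)=0$, also $\dim\Ext^1(F,A)=m-1$. A point of $\gamma^{-1}(F)$ is determined by its extension class up to a scalar. Hence
\begin{equation}\label{five}
\dim\gamma(W)\ge(m+3)-(m-2)=5,
\end{equation}
and $\gamma$ is injective if $m=2$.

Put $\varphi=g^*g$. The inclusions $\varphi(A)\subset g^*(P_x)\subset DA$ give an exact sequence
$$0\to F\to\operatorname{coker}\varphi\to F'\to0 .$$
The subsheaf $F\subset\operatorname{coker}\varphi$ determines $g^*(P_x)$, and therefore $(x,[g])$. So the fibre of $q$ over $[\varphi]$ injects into the Quot scheme of $\operatorname{coker}\varphi$, whose tangent space is $\Hom(F,F')$. We deduce
\begin{equation}\label{three}
\dim\Hom(F,F')\ge\dim W-2=m+1\ge3 .
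\end{equation}
The divisor of $\det\varphi$ is twice the support of $F$, and by Lemma \ref{rigid}(c) the map $\det:\p(V)\to|4H|$ is a finite morphism. Thus $q$ is constant whenever the support of $F$ is, and the same argument shows:
\begin{equation}\label{const}
\text{if the support of $F$ is constant on $W$, then }\dim\Hom(F,F')\ge5 .
\end{equation}

We claim that a general $F$ is an $\cO_C$-module for some $C\in|H|$. If not, its support consists of rational curves, by \eqref{three} and Lemma \ref{hom}. Rational curves do not move on $S$, so the support is constant. Then \eqref{const} contradicts Lemma \ref{hom}. Hence a general $F$ is a stable torsion free sheaf of rank two on an integral curve $C$ of arithmetic genus two.

Next we claim that this curve is smooth. The singular members of $|H|$ form the dual curve of $\Gamma$, which has geometric genus ten. As $W$ is unirational, a curve $C$ which is singular for general $F$ must be constant. The moduli space of stable torsion free sheaves of rank two and given degree on $C$ is irreducible of dimension five, because $C$ lies on a smooth surface \cite{Rego}. By \eqref{five} a general $F$ is then locally free on $C$. By \eqref{const}, for every smooth point $p\in C$ there is a nonzero map $F\to F'(-p)$. It is an isomorphism, since both sheaves are stable of the same class. Taking determinants, we find that $\cO_C(2p)$ does not depend on $p$, which is absurd.

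So a general $F$ is a stable bundle on a smooth curve $C$ of genus two. Trivialize $\alpha$ on $C$ by a twisted line bundle $N$. Then $F$ has odd degree $d=-1-2s(N)$ and $F'$ has degree $d+2$. The determinant of a map $F\to F'$ is a section of a line bundle of degree two. Hence the noninjective maps are cut out in $\p(\Hom(F,F'))$ by at most two quadrics. By stability, the kernel and the image of such a map are line subbundles of degrees $(d-1)/2$ and $(d+1)/2$ of $F$ and $F'$, and they determine the map up to a scalar. By Lemma \ref{genus2}(b) the quadrics cut out a finite set. Therefore $\dim\Hom(F,F')\le3$, and \eqref{three} gives $m=2$. Thus $\gamma(W)$ is birational to $X\times\p^1$.

The determinant of $F$ on $C$ is a point of a moduli space $J$ of $2\alpha$-twisted sheaves of rank one on the curves of $|H|$. These curves are integral, so $J$ is a smooth projective symplectic fourfold. The closure $\overline U$ of the image of $W$ in $J$ is unirational, hence isotropic, hence of dimension at most two. The bundles with a given determinant form an irreducible threefold, and $\dim\gamma(W)=5$. So $\overline U$ is a surface, and $\gamma(W)$ is birational to the space of all stable bundles on smooth curves whose determinant lies in $\overline U$. By Castelnuovo's theorem $\overline U$ is rational.

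Finally, the obstruction to a universal sheaf on $J\times S$ is a class in $\Br(J)$. It vanishes on a desingularization of $\overline U$, which is a smooth projective rational surface. Hence a universal line bundle $\xi$ exists over a dense open subset $U\subset\overline U$.
\end{proof}

\section{Stable rationality of cubics in \texorpdfstring{$\cC_{32}$}{C32} via specialization}

The next two statements make up the Theorem of the Introduction. If $T\cdot h^2=a_0$, $T\cdot\Sigma=a_1$ and $T^2=a_2$, then
\begin{equation}\label{disc}
\operatorname{disc}\langle h^2,\Sigma,T\rangle=32a_2-44a_0^2+20a_0a_1-3a_1^2,
\end{equation}
which is odd exactly when $T\cdot\Sigma$ is odd.

\begin{thm}\label{main}
Let $[X]\in\cC_{32}$ and suppose that $T\cdot\Sigma$ is odd for some $T\in A(X)$. Then $X\times\p^1$ is rational.
\end{thm}

\begin{proof}
The cubic $X$ is a specialization of cubics whose lattice of Hodge classes is the saturation of $\langle h^2,\Sigma,T\rangle$. Rationality specializes in smooth projective families \cite[Theorem 1]{KT}. So we may assume that $A(X)$ has rank three and odd discriminant. Let $(S,\alpha)$ be the twisted K3 surface defined at the beginning of Section \ref{herm}.

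We first check that $\alpha=0$. Let $z\in\widetilde H$ be a Hodge class corresponding to $T$ under \eqref{proj}. Then $3\langle z,u\rangle\equiv T\cdot\kappa\equiv T\cdot\Sigma \pmod 2$. As $\langle\mu,u\rangle=-4$, some integral combination of $z$ and $\mu$ has the form $(1,z',*)$. This is a Hodge class, so $(B-z')\cdot\sigma=0$, which means $\alpha=0$.

Suppose that there is $e\in\Pic(S)$ with $e^2=-2$ and $e\cdot H=0$. Choose the sign and $n\in\Z$ so that the Hodge class $(0,\pm e,n)$ has product $k\in\{0,1,2\}$ with $\mu$. Its projection to $L^\vee$ has square $-(6+2k^2)/3$. By \eqref{proj}, $h^2$ lies in a rank two sublattice of $A(X)$ of discriminant $6$, $8$ or $14$. Discriminants $2$ and $6$ do not occur on smooth cubics \cite{Has00}, so $[X]\in\cC_8\cup\cC_{14}$. Every cubic in $\cC_{14}$ is rational, see \cite{RS1}. If $X$ contains a plane $\Pi$, the primitive class $h^2-\Pi$ has odd intersection with some element of $A(X)$, because the discriminant of $A(X)$ is odd. Then $X$ is rational by \cite{Has99}.

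We may therefore assume that no such $e$ exists, so that $S$ is a double plane branched along a smooth sextic. Let the period vary in the period domain of $\langle\lambda,\mu,u\rangle^\perp\subset\widetilde H$. After passing to a suitable arithmetic quotient, both the cubic and the pair $(S,b\bmod4)$ depend algebraically on the period \cite{Bor}. Choose a curve through the period of $X$ and a very general period. After a base change we get a smooth pointed curve $(\Delta,0)$ with
\begin{itemize}
\item a smooth family of cubics $\mathcal X\to\Delta$, with $\mathcal X_0=X$ and with $A(\mathcal X_t)=\langle h^2,\Sigma\rangle$ for very general $t$;
\item the corresponding smooth family of double planes $\mathcal S\to\Delta$;
\item a class $\beta\in H^2(\mathcal S,\mu_4)$ inducing $\alpha$ on every fibre.
\end{itemize}

A local parameter at $0$ defines $\operatorname{Spec}R\to\Delta$. All these data are defined over a countable algebraically closed field $k_0$. A very general $t\in\Delta(\C)$ embeds $k_0(\Delta)$ in $\C$, and there is an isomorphism $\C\cong\K$ over $k_0(\Delta)$. It carries $(\mathcal X_t,\mathcal S_t,\beta_t)$ to $(\mathcal X_\K,\mathcal S_\K,\beta_\K)$. The conclusion of Theorem \ref{fibration} is algebraic, so it holds over $\K$. Let $Y\to U$ be the resulting fibration, birational to $\mathcal X_\K\times\p^1$.

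Let $\LL/\K$ be a henselian valued extension, with valuation ring $O$ and residue field $k\supset\C$, and let $y\in U(\LL)$. The curve $C_y$ is the preimage of a line in $\p^2_\LL$. So it extends to a projective relative curve $\mathcal D\subset\mathcal S_O$, whose closed fibre $\mathcal D_k$ maps to $S$. Since $\alpha=0$ on $S$, the restriction of $\beta$ to $\mathcal D_k$ is the first Chern class modulo $4$ of a line bundle. This line bundle lifts to $\mathcal D$, because $O$ is henselian and $\dim\mathcal D_k=1$ \cite[21.9.12]{EGA}. Proper base change gives $H^2(\mathcal D,\mu_4)\cong H^2(\mathcal D_k,\mu_4)$. Hence $\beta|_{\mathcal D}$ is a first Chern class as well, and $\alpha$ vanishes on $C_y$.

Thus $C_y$ has an $\alpha$-twisted line bundle $N$ defined over $\LL$, and
$$Y_y\cong\SU_{C_y}(2,\xi_y\otimes N^{-2}).$$
This variety is $\LL$-rational by Lemma \ref{genus2}(a). Theorem \ref{criterion}, applied to $\mathcal X_R\times\p^1$, shows that $X\times\p^1$ is rational.
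\end{proof}

\begin{thm}\label{loci}
For every $\delta\equiv5\pmod 8$ with $\delta>64$ there is a divisor in $\cC_{32}$ whose members satisfy the hypothesis of Theorem \ref{main} and whose very general member has $A(X)$ of rank three and discriminant $\delta$. Such a very general member lies in no $\cC_d$ with $d\neq32$ and $d<3\delta/32$. The cubics satisfying the hypothesis of Theorem \ref{main} are dense in $\cC_{32}$ for the Euclidean topology.
\end{thm}

\begin{proof}
Let $K=\langle h^2,\Sigma\rangle$, a primitive sublattice of the unimodular lattice $H^4$. The squares of $1,3,\dots,15$ represent all classes modulo $64$ that are $\equiv1\pmod8$. So $\delta=32a_2-3a_1^2$ with $a_1$ odd and $a_2$ even. The lattice $K^\perp$ contains a hyperbolic plane \cite{Has00}, with standard basis $f_1,f_2$. Choose $T_0$ orthogonal to $h^2,f_1,f_2$ with $T_0\cdot\Sigma=a_1$. Then $T_0^2$ is even, so $T=T_0+f_1+nf_2$ has square $a_2$ for a suitable $n$. The lattice $K+\Z T$ is primitive, because $T\cdot f_2=1$. By \eqref{disc} it is positive definite of discriminant $\delta$.

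In any positive definite lattice of rank three and discriminant $\delta$ containing $K$ primitively, a vector $T'\notin K$ has a component of square at least $\delta/32$ orthogonal to $K$. Hence
$$\operatorname{disc}\langle h^2,T'\rangle\ge3\delta/32 .$$
For $\delta>64$ this excludes the discriminants $2$ and $6$. By \cite[Theorem 1.1]{Laza}, a very general period orthogonal to $K+\Z T$ is then the period of a smooth cubic. This proves the first two assertions.

The projections to $K^\perp\otimes\mathbb R$ of the classes $T$ with $T\cdot\Sigma$ odd contain a coset of $K^\perp$, so their directions are dense. Every period is orthogonal to some positive real vector. It is therefore a limit of periods orthogonal to such classes $T$.
\end{proof}

For a fixed $\delta$ there are only finitely many such rank three lattices in $H^4$ up to monodromy. The inequality above thus shows that a given $\cC_d$, $d\ne32$, contains only finitely many of the divisors covered by Theorem \ref{main}.

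\begin{rmk}
The cubics of Theorem \ref{main} have $\alpha=0$, so they have an associated K3 surface and lie in some admissible Hassett divisor \cite[Theorem 3.1]{AT}. By Theorem \ref{loci}, for the very general member of our families the smallest such admissible discriminant tends to infinity with $\delta$. For $\delta>448$ this member lies in no $\cC_d$ with $d\le42$ other than $\cC_{32}$.
\end{rmk}

\begin{rmk}
The complete analogue for $\cC_{32}$ of the result of \cite{Singh} would say that every member with an associated K3 surface is rational. We do not prove this. Our argument says nothing about the members which have an associated K3 surface although $\alpha\neq0$, and it concerns $X\times\p^1$ and not $X$ itself.
\end{rmk}

\begin{thebibliography}{LLSvS}

\bibitem[AG]{AG} N. Addington, F. Giovenzana, \emph{On the period of Lehn, Lehn, Sorger, and van Straten's symplectic eightfold}, arXiv:2003.10984.

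\bibitem[AHTV]{AHTV} N. Addington, B. Hassett, Y. Tschinkel, A. V\'arilly-Alvarado, \emph{Cubic fourfolds fibered in sextic del Pezzo surfaces}, Amer. J. Math. \textbf{141} (2019).

\bibitem[AT]{AT} N. Addington, R. Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math. J. \textbf{163} (2014).

\bibitem[Bor]{Bor} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972).

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES \textbf{32} (1967).

\bibitem[FL]{FL} Y.-W. Fan, K.-W. Lai, \emph{New rational cubic fourfolds arising from Cremona transformations}, arXiv:2003.00366.

\bibitem[FMOS]{FMOS} L. Flapan, E. Macr\`i, K. O'Grady, G. Sacc\`a, \emph{The geometry of antisymplectic involutions, I}, arXiv:2102.02161.

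\bibitem[Has99]{Has99} B. Hassett, \emph{Some rational cubic fourfolds}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem[Has00]{Has00} B. Hassett, \emph{Special cubic fourfolds}, Compositio Math. \textbf{120} (2000).

\bibitem[Has24]{Has24} B. Hassett, \emph{Cubic fourfolds of discriminant 24 and rationality}, arXiv:2411.04222.

\bibitem[HK]{HK} E. Hrushovski, D. Kazhdan, \emph{Integration in valued fields}, in: Algebraic geometry and number theory, Progr. Math. \textbf{253}, Birkh\"auser, 2006.

\bibitem[Huy]{Huy} D. Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. \textbf{153} (2017).

\bibitem[HS]{HS} D. Huybrechts, P. Stellari, \emph{Equivalences of twisted K3 surfaces}, Math. Ann. \textbf{332} (2005).

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

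\bibitem[KT]{KT} M. Kontsevich, Y. Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019).

\bibitem[Lan]{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[Laz]{Laza} R. Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. \textbf{172} (2010).

\bibitem[LLSvS]{LLSvS} C. Lehn, M. Lehn, C. Sorger, D. van Straten, \emph{Twisted cubics on cubic fourfolds}, J. Reine Angew. Math. \textbf{731} (2017).

\bibitem[Mar]{Mar} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in: Complex and differential geometry, Springer Proc. Math. \textbf{8}, 2011.

\bibitem[NR]{NR} M. S. Narasimhan, S. Ramanan, \emph{Moduli of vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{89} (1969).

\bibitem[New]{New} P. E. Newstead, \emph{Stable bundles of rank 2 and odd degree over a curve of genus 2}, Topology \textbf{7} (1968).

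\bibitem[NO]{NO} J. Nicaise, J. C. Ottem, \emph{A refinement of the motivic volume, and specialization of birational types}, arXiv:2004.08161.

\bibitem[NS]{NS} J. Nicaise, E. Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019).

\bibitem[OAI]{OAI} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[Ou]{Ouchi} G. Ouchi, \emph{Lagrangian embeddings of cubic fourfolds containing a plane}, Compos. Math. \textbf{153} (2017).

\bibitem[Reg]{Rego} C. J. Rego, \emph{Compactification of the space of vector bundles on a singular curve}, Comment. Math. Helv. \textbf{57} (1982).

\bibitem[RS19]{RS1} F. Russo, G. Staglian\`o, \emph{Congruences of 5-secant conics and the rationality of some admissible cubic fourfolds}, Duke Math. J. \textbf{168} (2019).

\bibitem[RS23]{RS2} F. Russo, G. Staglian\`o, \emph{Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds}, J. Eur. Math. Soc. \textbf{25} (2023).

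\bibitem[Sin]{Singh} S. K. Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.

\bibitem[TZ]{TZ} Y. Tschinkel, Z. Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[YY]{YY} S. Yang, X. Yu, \emph{On lattice polarizable cubic fourfolds}, arXiv:2103.09132.

\bibitem[Yos]{Yos} K. Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Adv. Stud. Pure Math. \textbf{45} (2006).

\end{thebibliography}

\end{document}
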